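\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\tf}{\mathtt F}
\newcommand{\rme}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Stable Limits for Supercritical Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

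\begin{document}

\begin{abstract}
We determine the fluctuations of the two-dimensional lattice Stochastic Heat Equation at any fixed disorder strength, on all spatial scales that grow exponentially in time. The limit is a stable noise, whose index runs through $(0,2)$ as the scale increases, and then Gaussian white noise. The transition from extinction to averaging is sharp, and the maximum of the corresponding KPZ solution is asymptotically Gumbel. These facts follow from a result on directed polymers which holds in every dimension throughout very strong disorder: the moment Lyapunov exponent is analytic and strictly convex on $(0,\infty)$, and the upper tail of the partition function has exact asymptotics at every exponential level above the free energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the partition functions of directed polymers in random environment at a \emph{fixed} disorder strength, with the two-dimensional model as the main example. These partition functions are polynomial chaos in the disorder. They solve a discretized multiplicative Stochastic Heat Equation (SHE), and their logarithms solve a discretized KPZ equation.

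In dimension two, much is known when the disorder strength vanishes with the size of the system. Below a critical window the fluctuations are Gaussian, and Caravenna and Cottini \cite{CC22} gave a general criterion for such limits of \emph{subcritical} chaos. Inside the window the limit is the Stochastic Heat Flow. Above the window the chaos is \emph{supercritical}, and to our knowledge its non-Gaussian limits have not been identified (see the discussion in Section~\ref{sec:appl}). We identify them here for every fixed disorder strength.

\smallskip
Section~\ref{sec:moments} contains our general result on the partition function $Z_N$, valid in any dimension as soon as the free energy is negative. We obtain exact asymptotics for $\bbE[Z_N^\alpha]$ for \emph{every real} $\alpha>0$, with an exponent that is analytic in $\alpha$ (Theorem~\ref{th:moments}), and exact asymptotics for upper tail probabilities (Theorem~\ref{th:tail}). No integrability is assumed.

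\smallskip
In Section~\ref{sec:appl} we look at the field of partition functions on exponentially large scales. There are two applications.
\begin{itemize}
\item We find the limit of the SHE solution on every such scale. It is an \emph{$\alpha$-stable noise} up to an explicit threshold and a Gaussian noise from there on (Theorem~\ref{th:stable}). This settles, for the lattice equation at fixed disorder strength, two conjectures and a question of Berger, Caravenna and Turchi \cite{BCT25} (Corollary~\ref{cor:sharp}).
\item We show that the maximum of the KPZ solution has a \emph{Gumbel limit} (Theorem~\ref{th:max}).
\end{itemize}

\smallskip
The proofs occupy Sections~\ref{sec:proof-moments}--\ref{sec:proof-max}, except for one lemma which is proved in Appendix~\ref{sec:app}.

\section{Sharp asymptotics for moments and tails}\label{sec:moments}

\subsection{The model}
Let $S$ be the simple random walk on $\Z^d$, $d\ge1$, with transition matrix $q$ and expectation $\mathrm E$. We write $|x|$ for the $\ell^1$ norm on $\Z^d$. The disorder $(\omega(n,x))_{n\in\N,x\in\Z^d}$ is an i.i.d.\ family with law $\bbP$. We assume that
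\begin{equation}\label{eq:omega}
\lambda(\beta):=\log\bbE[\rme^{\beta\omega}]<\infty\quad\forall\beta\in\R,
\qquad\text{and that the law of $\omega$ is non-lattice},
\end{equation}
i.e.\ its support is not contained in an arithmetic progression. We fix $\beta>0$ and set
\[
\zeta(n,x):=\rme^{\beta\omega(n,x)-\lambda(\beta)},\qquad
Z_N(x):=\mathrm E\bigg[\prod_{n=1}^N\zeta(n,S_n)\,\bigg|\,S_0=x\bigg],\qquad Z_N:=Z_N(0).
\]
The \emph{free energy} and the \emph{moment Lyapunov exponent} are
\[
\tf:=\lim_{N\to\infty}\frac1N\bbE[\log Z_N],\qquad
\gamma(\alpha):=\lim_{N\to\infty}\frac1N\log\bbE[Z_N^\alpha]\quad(\alpha\ge0).
\]
The limits exist because, by Jensen's inequality, the sequences are subadditive or superadditive. The function $\gamma$ is finite and convex, with $\gamma(0)=\gamma(1)=0$. The concentration bound $\bbE[\rme^{\alpha(\log Z_N-\bbE\log Z_N)}]\le\rme^{C\alpha^2N}$ for $0\le\alpha\le\frac12$, see \cite[Section~6]{LW09}, gives
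\begin{equation}\label{eq:slope}
\gamma(\alpha)/\alpha\downarrow\tf\qquad\text{as }\alpha\downarrow0.
\end{equation}

Throughout the paper we assume \emph{very strong disorder}:
\begin{equation}\label{eq:vsd}
\tf<0.
\end{equation}
This holds for \emph{all} $\beta>0$ in dimensions $d=1$ \cite{CV06} and $d=2$ \cite{Lac10}. In dimensions $d\ge3$ it holds exactly in the strong disorder phase \cite{JL24,JL25}.

\subsection{Moments and large deviations}
Our first result describes all positive moments.

\begin{theorem}[Moments of real order]\label{th:moments}
Assume \eqref{eq:omega} and \eqref{eq:vsd}. Then $\gamma$ is real analytic on $(0,\infty)$, with $\gamma''>0$. For every $\alpha>0$ there are $C_\alpha\in(0,\infty)$ and $\eta>0$ such that
\[
\bbE[Z_N^\alpha]=C_\alpha\,\rme^{N\gamma(\alpha)}\big(1+O(\rme^{-\eta N})\big).
\]
\end{theorem}

Let us define
\[
J(\alpha):=\alpha\gamma'(\alpha)-\gamma(\alpha),\qquad
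v_{\max}:=\beta\operatorname*{ess\,sup}\omega-\lambda(\beta)\in(0,\infty].
\]
The function $J$ is strictly increasing, with $J(0+)=0$. Since $Z_N\le\rme^{Nv_{\max}}$, the next result covers the whole interior of the upper large deviation range.

\begin{theorem}[Sharp large deviations]\label{th:tail}
Assume \eqref{eq:omega} and \eqref{eq:vsd}. Then $\gamma'$ maps $(0,\infty)$ bijectively onto $(\tf,v_{\max})$, and for $v=\gamma'(\alpha)$ we have, as $N\to\infty$,
\[
\bbP\big(Z_N\ge\rme^{vN}\big)\sim\frac{C_\alpha}{\alpha\sqrt{2\pi\gamma''(\alpha)N}}\;\rme^{-NJ(\alpha)}.
\]
In particular, the rate function $v\mapsto J(\alpha)$ is analytic and strictly convex on $(\tf,v_{\max})$.
\end{theorem}

\begin{remark}[Earlier work]
Integer moments are governed by a Schr\"odinger operator for finitely many particles, but this description is lost for other orders. Large deviations of $\log Z_N$ have been studied on the exponential scale \cite{Ben09}. Rate functions and fractional exponents have been computed for integrable models in $d=1$, such as the log-gamma polymer \cite{GS13} and the continuum SHE \cite{DT21}. In $d=2$ there are recent bounds on fractional moments and on the free energy for small $\beta$ \cite{BCT25,BTZ26,BN26}. We are not aware of earlier proofs of Theorems~\ref{th:moments} and~\ref{th:tail} for a non-integrable polymer, even in $d=1$.
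\end{remark}

The proof regards $Z_N$ as the norm of a product of random matrices. For matrices of fixed size, such results follow from the spectral method of Le Page \cite{LP82}; see \cite{BM16} for sharp large deviations. Our matrices are infinite, so the projective space is not compact and there is no uniform contraction. Both difficulties are resolved by one estimate (Proposition~\ref{pr:pair}): \emph{pairs of paths that never meet give an exponentially negligible contribution to every moment}.

\section{Applications to the Stochastic Heat Equation}\label{sec:appl}

\subsection{From subcritical to supercritical chaos}
Up to a time reversal, the field $(Z_N(x))_{x\in\Z^d}$ is the solution at time $N$ of the lattice SHE with initial condition $1$, see \cite[Section~3]{CC22}. Consider $d=2$, with $\omega$ of unit variance, and let first $\beta^2\sim\pi\hat\beta^2/\log N$.

For $\hat\beta<1$, diffusive averages of this field have Gaussian fluctuations \cite{CSZ17,CC22}, and this persists up to the critical window around $\hat\beta=1$ \cite{CCR25}. In the window, the field converges to the Stochastic Heat Flow \cite{CSZ23} and its centered logarithm converges to the Critical 2D KPZ Process \cite{B+26}. For fixed $\beta>0$, chaos of bounded order carry an exponentially small fraction of the variance, so the subcriticality condition of \cite{CC22} fails.

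Berger, Caravenna and Turchi \cite{BCT25} proved that above the window the relevant spatial scales are exponentially large. For fixed $\beta$, averages on the scale $\rme^{cN}$ vanish if $c$ is small and obey a law of large numbers if $c$ is large. They proved analogous statements for the Stochastic Heat Flow, and in that setting they conjectured that the transition is sharp, both for the average and for the total mass. They also asked whether a random limit appears at the critical scale, see \cite[Section~1.3]{BCT25}.

\subsection{Main result I (stable and Gaussian fluctuations)}
Given $\alpha>0$ and $w\in\R$, we say that a sequence $L_N$ lies in the \emph{window $(\alpha,w)$} if
\begin{equation}\label{eq:window}
\frac{d\log L_N-NJ(\alpha)}{\alpha\sqrt{N\gamma''(\alpha)}}\;\xrightarrow[N\to\infty]{}\;w .
\end{equation}
For instance, $L_N=\rme^{cN}$ lies in the window $(\alpha,0)$ when $dc=J(\alpha)$. We then set
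\begin{equation}\label{eq:bN}
b_N:=\bigg(\frac{c_\alpha\,\rme^{-w^2/2}}{\sqrt{2\pi\gamma''(\alpha)N}}\;L_N^d\,\rme^{N\gamma(\alpha)}\bigg)^{1/\alpha},
\end{equation}
where $c_\alpha\in(0,\infty)$ is the constant of Proposition~\ref{pr:llt} below (one has $c_1=1$).

For $\alpha\in(0,2)$, the \emph{totally skewed $\alpha$-stable noise} $\xi_\alpha$ on $\R^d$ is defined by
\[
\log\bbE\big[\rme^{i\langle\xi_\alpha,\varphi\rangle}\big]
=\int_{\R^d}\dd x\int_0^\infty\big(\rme^{iy\varphi(x)}-1-iy\varphi(x)\chi_\alpha(y)\big)\frac{\dd y}{y^{1+\alpha}},
\]
where $\chi_\alpha:=0$ for $\alpha<1$, $\chi_1(y):=\ind_{\{y\le1\}}$ and $\chi_\alpha:=1$ for $\alpha>1$. We denote by $\Phi$ the standard normal distribution function.

\begin{theorem}[Fluctuations at fixed disorder strength]\label{th:stable}
Assume \eqref{eq:omega} and \eqref{eq:vsd}; in $d=2$ this allows any $\beta>0$. Let $\varphi\in C_c^1(\R^d)$.
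\begin{enumerate}
\item If $L_N$ lies in the window $(\alpha,w)$ with $\alpha\in(0,2)$, then
\[
\frac1{b_N}\sum_{x\in\Z^d}\varphi\big(\tfrac x{L_N}\big)\big(Z_N(x)-m_N\big)\;\xrightarrow{\ d\ }\;\langle\xi_\alpha,\varphi\rangle .
\]
Here $m_N=0$ for $\alpha<1$ and $m_N=1$ for $\alpha>1$. For $\alpha=1$, $m_N$ is a deterministic sequence, independent of $\varphi$, with $m_N\to\Phi(w)$.
\item If \eqref{eq:window} holds with $\alpha=2$ and $w\in(-\infty,+\infty]$, then
\[
\frac1{\sqrt{c_2L_N^d\rme^{N\gamma(2)}}}\sum_{x\in\Z^d}\varphi\big(\tfrac x{L_N}\big)\big(Z_N(x)-1\big)\;\xrightarrow{\ d\ }\;\mathcal N\big(0,\Phi(w)\|\varphi\|_{L^2}^2\big).
\]
\end{enumerate}
\end{theorem}

Every scale $\rme^{cN}$ with $c>0$ falls in one of these cases. Let $\alpha_0\in(0,1)$ be the unique minimizer of $\gamma$, and define
\[
\tilde c:=\frac{J(\alpha_0)}d=-\frac{\min\gamma}d,\qquad
\hat c:=\frac{J(1)}d=\frac{\gamma'(1)}d,\qquad\text{so that}\quad 0<\tilde c<\hat c .
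\]

\begin{corollary}[Two sharp transitions]\label{cor:sharp}
Let $\varphi\in C^1_c(\R^d)$ be non-negative and not zero, and set $\mathcal Z_N:=\sum_x\varphi(x/L_N)Z_N(x)$.
\begin{enumerate}
\item If $L_N=\rme^{cN}$, then $L_N^{-d}\mathcal Z_N$ converges in probability to $0$, to $\frac12\int\varphi$ or to $\int\varphi$, according to whether $0<c<\hat c$, $c=\hat c$ or $c>\hat c$. In the window $(1,w)$ the limit is $\Phi(w)\int\varphi$.
\item If $L_N=\rme^{cN}$, then $\mathcal Z_N$ converges in probability to $0$ for $0<c\le\tilde c$, and to $\infty$ for $c>\tilde c$. If $L_N=N^{1/(2d)}\rme^{\tilde cN}$, then $\mathcal Z_N$ converges in law, without any normalization, to a positive multiple of $\langle\xi_{\alpha_0},\varphi\rangle$.
\end{enumerate}
\end{corollary}

At the critical scale $\hat c$ the average therefore stays deterministic. Randomness appears at the next order, $N^{-1/2}$, and it is $1$-stable.

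\begin{remark}[Earlier work]
The phase diagram has the same shape as for sums of i.i.d.\ random exponentials \cite{BBM05}. For the parabolic Anderson model, stable limits are known for certain static potentials \cite{GSc15}. For potentials which are white in time, the laws of large numbers and central limit theorems of \cite{CM07,KY22} hold on sufficiently large exponential scales. The new content of Theorem~\ref{th:stable} is the stable regime and the two windows $\alpha=1,2$. These require tail estimates that are exact up to a factor $1+o(1)$.
\end{remark}

\subsection{Main result II (maximum of the KPZ solution)}
In the critical window, the maximum of $\log Z_N(x)$ is studied in \cite{CNZ26}. At fixed disorder strength we have the following.

\begin{theorem}[Gumbel limit]\label{th:max}
Assume \eqref{eq:omega} and \eqref{eq:vsd}. For every $\alpha>0$ there is $\kappa_\alpha\in(0,\infty)$ such that, if $L_N$ lies in a window $(\alpha,w)$, then for all $s\in\R$
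\[
\lim_{N\to\infty}\bbP\Big(\max_{x\in[1,L_N]^d\cap\Z^d}\log Z_N(x)\le\log b_N+s\Big)=\exp\big(-\kappa_\alpha\rme^{-\alpha s}\big).
\]
\end{theorem}

For $L_N^d=\rme^{NJ(\alpha)}$, the centering is $\gamma'(\alpha)N-\frac1{2\alpha}\log N$ plus a constant.

\subsection{Conclusions and perspectives}
Our estimates are not uniform as $\beta\downarrow0$. Hence they do not cover the regime $\hat\beta>1$ with vanishing $\beta$, and the conjectures of \cite{BCT25} for the Stochastic Heat Flow itself are not proved here. We expect Theorem~\ref{th:stable} to hold in both settings. The estimates also degenerate as $\alpha\downarrow0$, which corresponds to subexponential scales and to the typical fluctuations of $\log Z_N$.

\section{Proof of Theorem~\ref{th:moments}}\label{sec:proof-moments}

\subsection{Preparation}
We fix $\alpha>0$ and abbreviate $\gamma=\gamma(\alpha)$. The constants $C<\infty$ and $\eta>0$ may depend on $d,\beta,\alpha$ and on the law of $\omega$, and may change from line to line.

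The \emph{weight} of a nearest neighbor path $(\pi_0,\dots,\pi_n)$ is $(2d)^{-n}\prod_{k=1}^n\zeta(k,\pi_k)$. The weight of a tuple of paths is the product of their weights. Let $M_n(x,y)$ be the total weight of the paths of length $n$ from $x$ to $y$. Then $M_n$ is the product of the i.i.d.\ matrices $q\operatorname{diag}(\zeta(k,\cdot))$, $k\le n$. We regard functions on $\Z^d$ as row vectors, so that $Z_n(x)=\|\delta_xM_n\|_1$.

Assumption \eqref{eq:vsd} enters this section only through the next lemma, proved in Appendix~\ref{sec:app}.

\begin{lemma}[Strict superadditivity]\label{le:super}
For all $\alpha_1,\alpha_2>0$ we have $\gamma(\alpha_1)+\gamma(\alpha_2)<\gamma(\alpha_1+\alpha_2)$.
\end{lemma}

The proof of Theorem~\ref{th:moments} has four parts. We first bound the weight of non-intersecting paths. We deduce that $M_n$ contracts directions and localizes them. This makes a family of transfer operators quasi-compact. We finally identify their peripheral spectrum.

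\subsection{Non-intersecting paths}
Two paths \emph{meet} at time $k\ge1$ if they are at the same site at that time. Let $D_n(x,x')$ be the total weight of the pairs of paths of length $n$ which start from $x$ and $x'$ and never meet.

\begin{proposition}\label{pr:pair}
We have $\sup_{x,x'}\bbE[D_n(x,x')^{\alpha/2}]\le C\rme^{n(\gamma-\eta)}$.
\end{proposition}

\begin{proof}
Fix an even integer $m\ge\alpha$ and set $p:=\alpha/m\le1$. We work with $m$-tuples of paths with given starting points $x_1,\dots,x_m$.

\smallskip\noindent\emph{Step 1: two groups of paths.}
Let $m=m_1+m_2$ with $m_1,m_2\ge1$. Let $\Sigma$ be the total weight of the tuples of length $\ell$ in which none of the first $m_1$ paths meets any of the last $m_2$. We claim that
\begin{equation}\label{eq:split}
\bbE[\Sigma^p]\le\bbE[Z_\ell^{pm_1}]\;\bbE[Z_\ell^{pm_2}].
\end{equation}
In the spirit of Kahane's convexity inequality \cite{Kah85}, we let the last $m_2$ paths use an independent copy $\zeta'$ of the disorder, changing one space-time site at a time. No site is visited by both groups. Hence, given all the other variables, one such change replaces $\Sigma_0+P_1(\zeta)+P_2(\zeta)$ by $\Sigma_0+P_1(\zeta)+P_2(\zeta')$, where $\Sigma_0\ge0$ and $P_1,P_2\ge0$ are non-decreasing. By concavity, $G(s,s'):=(\Sigma_0+P_1(s)+P_2(s'))^p$ satisfies
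\[
G(s,s)+G(s',s')\le G(s,s')+G(s',s).
\]
So the $p$-th moment does not decrease. After all the changes we drop the constraint on the paths, and \eqref{eq:split} follows by independence and H\"older's inequality.

\smallskip\noindent\emph{Step 2: most blocks are connected.}
The \emph{meeting graph} of a tuple in a time interval has vertices $1,\dots,m$, with an edge when the two paths meet in that interval. By \eqref{eq:split} and Lemma~\ref{le:super}, there is $\eta_0>0$ with the following property. For large $\ell$, the total weight of the tuples of length $\ell$ with disconnected meeting graph has $p$-th moment at most $\rme^{\ell(\gamma-2\eta_0)}$. Without any constraint, the $p$-th moment is at most $\bbE[Z_\ell^\alpha]=\rme^{\ell\gamma+o(\ell)}$. Both bounds are uniform in the starting points.

Let $K:=\lfloor n/(m\ell)\rfloor$ and cut $\{1,\dots,Km\ell\}$ into $Km$ blocks of length $\ell$. Let $B$ be the total weight of the tuples of length $n$ whose meeting graph is disconnected in at least $K/2$ blocks. We decompose $B$ according to the set of these blocks and to the positions of the paths at the end of each block. Since $s\mapsto s^p$ is subadditive and different blocks are independent,
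\begin{equation}\label{eq:B}
\bbE[B^p]\le C_\ell\,\big(2(2\ell+1)^{dm}\rme^{\ell\gamma+o(\ell)}\big)^{Km}\rme^{-\eta_0\ell K}\le C\rme^{n(\gamma-\eta)},
\end{equation}
provided $\ell$ is large enough. We now fix such an $\ell$.

\smallskip\noindent\emph{Step 3: random relabelling.}
Given a tuple, at each time $k=1,\dots,n$ in turn, permute the futures of the paths by a uniform permutation among those that preserve the positions at time $k$. Each of these operations is a symmetric Markov kernel on tuples which preserves the weight and the starting points. Therefore the measure on tuples given by the weights is invariant. Equivalently, call the original paths \emph{strands}: then $m$ labels travel along the strands, and labels at the same site are shuffled uniformly.

Group the blocks into $K$ runs of $m$ consecutive blocks. Consider a run in which the strands have a connected meeting graph in every block. Suppose that labels $1$ and $2$ enter the run on strands $i$ and $j$. The set of strands that can be reached from $i$, by jumping at meetings in chronological order, gains an element in each block until it contains all strands. So some sequence of jumps leads from $i$ to $j$. Move label $1$ along this sequence by transpositions, with no other shuffle, until it first shares a site with strand $j$. Up to that time label $2$ stays on $j$, so the two labels meet. This prescription has probability at least $c:=(m!)^{-m\ell}$.

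A tuple which is not counted in $B$ has at least $K/2$ such runs. After relabelling, its paths $1$ and $2$ thus avoid each other with probability at most $(1-c)^{K/2}$. Taking $(x_1,\dots,x_m)=(x,x',\dots,x,x')$, we get
\[
D_n(x,x')^{m/2}\le B+(1-c)^{K/2}\prod_{i=1}^mZ_n(x_i).
\]
We raise this to the power $p$ and conclude by \eqref{eq:B} and H\"older's inequality.
\end{proof}

\subsection{Contraction and localization}
Set $a:=\min\{1,\alpha/2\}$ and $r:=\alpha/a\ge2$. For a real function $f$ on a countable set let
\[
[f]:=\sum_x|f(x)|^a,
\]
which satisfies the triangle inequality. Our state space is $\cX:=\{f:\Z^d\to[0,\infty):0<[f]<\infty\}$, with the metric $[f-g]$. We measure the distance between directions by
\[
\Delta(f,g):=\frac{[f\wedge g]}{[f]\,[g]},\qquad\text{where}\quad(f\wedge g)(x,y):=f(x)g(y)-f(y)g(x).
\]
We will use two properties:
\begin{equation}\label{eq:Delta}
\Delta(f,g)\le\frac{2[f-g]}{\max\{[f],[g]\}},\qquad\quad[f-cg]\le\Delta(f,g)\,[f]\quad\text{for some }c\ge0.
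\end{equation}
The first holds because $f\wedge g=(f-g)\wedge g=(f-g)\wedge f$. The second holds because $[f\wedge g]\ge\sum_{y:g(y)>0}g(y)^a\,[f-\frac{f(y)}{g(y)}g]$.

For any real $f$ we have $[fM_n]\le\sum_x|f(x)|^a[\delta_xM_n]$, so Minkowski's inequality gives
\begin{equation}\label{eq:mink}
\bbE\big[[fM_n]^s\big]\le[f]^s\,\bbE\big[[\delta_0M_n]^s\big]\qquad\text{for }s\ge1.
\end{equation}
Since $Z_n^a\le[\delta_0M_n]\le(2n+1)^dZ_n^a$, we have
\[
\theta_n:=\bbE\big[[\delta_0M_n]^r\big]=\rme^{n\gamma+o(n)}.
\]

For $u\in\cX$, let $u^{(n)}$ be the restriction of $u$ to the ball of radius $2n$ around its lexicographically first maximizer. We set $\tau_n(u):=[u-u^{(n)}]/[u]$.

\begin{lemma}\label{le:contr}
Let $f,g\in\cX$ and write $u:=fM_n$, $v:=gM_n$. Then
\begin{align}
\bbE\big[\min\{[u],[v]\}^r\,\Delta(u,v)\big]&\le C\rme^{n(\gamma-\eta)}\,[f]^{r-1}[g]\,\Delta(f,g),\label{eq:K1}\\
\bbE\big[[u]^r\,\tau_n(u)\big]&\le C\rme^{n(\gamma-\eta)}\,[f]^r.\label{eq:K2}
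\end{align}
\end{lemma}

\begin{proof}
Exchanging the futures of two paths at their first meeting, as in \cite{KM59}, shows that
\[
|M_n(x,y)M_n(x',y')-M_n(x,y')M_n(x',y)|\le D_n(x,x').
\]
Since $u\wedge v=\frac12\sum_{x,x'}(f\wedge g)(x,x')\,(\delta_xM_n\wedge\delta_{x'}M_n)$, it follows that
\[
[u\wedge v]\le Cn^{2d}\sum_{x,x'}|(f\wedge g)(x,x')|^a\,D_n(x,x')^a.
\]
By Minkowski's inequality and Proposition~\ref{pr:pair}, the $L^{r/2}$ norm of $[u\wedge v]$ is at most $Cn^{2d}\rme^{2n(\gamma-\eta)/r}[f\wedge g]$. The integrand in \eqref{eq:K1} is at most $[u]^{r-2}[u\wedge v]$. So \eqref{eq:K1} follows from H\"older's inequality and \eqref{eq:mink}, with a smaller $\eta$.

For \eqref{eq:K2}, let $y^*$ be the maximizer of $u$. If $|y'-y^*|>2n$, then
\[
[u]\le\sum_{y:|y-y'|>2n}u(y)^a+(4n+1)^du(y^*)^a\le Cn^d\sum_{y:|y-y'|>2n}u(y)^a.
\]
We multiply by $u(y')^a$ and sum over such $y'$. Two paths of length $n$ whose endpoints are more than $2n$ apart cannot meet, hence
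\[
[u]^2\tau_n(u)\le Cn^d\sum_{|y-y'|>2n}\big(u(y)u(y')\big)^a\le Cn^{3d}\sum_{x,x'}f(x)^af(x')^aD_n(x,x')^a.
\]
We conclude as before.
\end{proof}

\subsection{The transfer operators}
A function on $\cX$ is called \emph{invariant} if it is unchanged by translations of $f$ and by multiplication of $f$ by positive constants. Let $\cB$ be the Banach space of invariant complex functions with
\[
\|\phi\|:=\|\phi\|_\infty+\Lip(\phi)<\infty,\qquad\Lip(\phi):=\sup_{\Delta(f,g)>0}\frac{|\phi(f)-\phi(g)|}{\Delta(f,g)}.
\]
Pairs with $\Delta(f,g)>\frac12$ contribute at most $4\|\phi\|_\infty$ to $\Lip(\phi)$. By \eqref{eq:Delta}, all other pairs can be rescaled so that
\begin{equation}\label{eq:normal}
[f]=1,\qquad[f-g]\le\Delta(f,g)\le\tfrac12.
\end{equation}
A locally bounded $\cB$-valued function of $z$ is holomorphic as soon as its values at each $f$ are, by Cauchy's estimates.

For $\Re z>a$ we define the test functions
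\begin{equation}\label{eq:tests}
\phi^{(1)}_z(f):=\frac{\|f\|_1^z}{[f]^{z/a}},\qquad
\phi^{(2)}_z(f):=\frac{\|fq\|_\infty^z}{[f]^{z/a}},\qquad
\phi^{(3)}_z(f):=\frac{\sum_y(fq)(y)^z}{[f]^{z/a}},
\end{equation}
and we also set $\phi_*(f):=\|f\|_\infty^\alpha/[f]^r$. They belong to $\cB$ and are holomorphic in $z$. Indeed, under \eqref{eq:normal} the quantities $[f]$, $\|f\|_1^a$, $\|f\|_\infty^a$ and the $\ell^1$ vector $((fq)(y)^a)_y$ change by at most $C\Delta(f,g)$ when $f$ is replaced by $g$, and $s\mapsto s^{z/a}$ is Lipschitz on bounded sets. Note that $\phi^{(i)}_\alpha\ge(2d)^{-\alpha}\phi_*$.

The transfer operator $T_z$ is defined by the case $n=1$ of
\[
T_z^n\phi(f)=\bbE\bigg[\Big(\frac{[fM_n]}{[f]}\Big)^{z/a}\phi(fM_n)\bigg],
\]
and the general case follows by independence. In particular $\bbE[Z_n^z]=T_z^n\phi^{(1)}_z(\delta_0)$.

\begin{lemma}[Quasi-compactness]\label{le:qc}
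The operators $T_z$ are bounded on $\cB$ and holomorphic in $z$ for $\Re z>a$. If $\Re z=\alpha$, the spectral radius of $T_z$ is at most $\rme^\gamma$, and its essential spectral radius is strictly smaller than $\rme^\gamma$.
\end{lemma}

\begin{proof}
Let $s:=\Re z/a>1$. Take $f,g$ as in \eqref{eq:normal}, let $u:=fM_n$, $v:=gM_n$, and set $U:=[u]$, $V:=[v]/[g]$. Then $|U-V|\le[u-v]+2\Delta(f,g)[v]$ and
\begin{multline*}
|U^{z/a}\phi(u)-V^{z/a}\phi(v)|\le2^s\Lip(\phi)\min\{[u],[v]\}^s\Delta(u,v)\\
+\tfrac{|z|}a\,\|\phi\|_\infty\max\{U,V\}^{s-1}|U-V|.
\end{multline*}
By \eqref{eq:mink} and H\"older's inequality, the last term has mean at most $C_z\|\phi\|_\infty\bbE[[\delta_0M_n]^s]\Delta(f,g)$, with $C_z$ locally bounded. The first term is at most $2^{s+1}\Lip(\phi)[u]^{s-1}[u-v]$ by \eqref{eq:Delta}, and it is handled in the same way. Hence $T_z$ is locally bounded in $z$, and therefore holomorphic.

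Let now $\Re z=\alpha$. Using \eqref{eq:K1} for the first term, we get
\begin{equation}\label{eq:LY}
\|T_z^n\phi\|\le C\rme^{n(\gamma-\eta)}\|\phi\|+C_z\theta_n\|\phi\|_\infty,
\end{equation}
which bounds the spectral radius. Let $|\phi|_n$ be the supremum of $|\phi|$ over the functions supported in the ball of radius $2n$ around the origin. By \eqref{eq:Delta} we have $|\phi(u)|\le|\phi|_n+2\Lip(\phi)\tau_n(u)$, so \eqref{eq:K2} gives
\[
\|T_z^n\phi\|_\infty\le C\rme^{n(\gamma-\eta)}\|\phi\|+\theta_n|\phi|_n.
\]
Combining this with two applications of \eqref{eq:LY}, we obtain
\[
\|T_z^{2n}\phi\|\le\rme^{n(2\gamma-\eta)+o(n)}\|\phi\|+C_z\theta_n^2\,|\phi|_n.
\]
By the Arzel\`a--Ascoli theorem, the unit ball of $\cB$ is totally bounded for the seminorm $|\cdot|_n$. Hence its image under $T_z^{2n}$ is covered by finitely many balls of radius $\rho_n=\rme^{n(2\gamma-\eta)+o(n)}$. By Nussbaum's formula \cite{Nus70}, the essential spectral radius is at most $\liminf_n\rho_n^{1/(2n)}<\rme^\gamma$. We recall that, outside the disc of that radius, the spectrum consists of isolated eigenvalues of finite algebraic multiplicity.
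\end{proof}

\subsection{The peripheral spectrum}
We write $T:=\rme^{-\gamma}T_\alpha$. This is a positive operator, which also acts on bounded measurable invariant functions.

\begin{lemma}[Spectral gap]\label{le:gap}
There are a strictly positive $h\in\cB$ with $h(\delta_0)=1$, and a positive functional $\nu$ with $\nu(\phi_*)>0$, such that $\|T^n\phi-\nu(\phi)h\|\le C\rme^{-\eta n}\|\phi\|$. For real $t\neq0$, the spectral radius of $T_{\alpha+it}$ is strictly smaller than $\rme^\gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1: a positive eigenfunction.}
By Lemma~\ref{le:qc}, the function $s\mapsto\sum_{n\ge0}s^nT^n\phi^{(1)}_\alpha$ extends meromorphically to a neighborhood of the closed unit disc. Its value at $\delta_0$ is $\sum_ns^n\rme^{-n\gamma}\bbE[Z_n^\alpha]$, which is singular at $s=1$ by Pringsheim's theorem. So there is a pole at $s=1$, of some order $k\ge1$. Its leading coefficient gives a non-zero $h\in\cB$ with $Th=h$, namely
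\[
H(f):=[f]^rh(f)=\lim_{s\uparrow1}\,(1-s)^k\sum_{n\ge0}s^n\rme^{-n\gamma}\,\bbE\big[\|fM_n\|_1^\alpha\big].
\]
The function $H$ is non-negative, non-decreasing and homogeneous of degree $\alpha$. As in \eqref{eq:mink} we have $\bbE[\|fM_n\|_1^\alpha]\le[f]^r\bbE[Z_n^\alpha]$, so $H(f)\le[f]^rH(\delta_0)$. Thus $H(\delta_0)>0$, and we normalize $H(\delta_0)=1$. Monotonicity then gives
\[
0<\phi_*\le h\le1,\qquad\bbE[H(fM_n)]=\rme^{n\gamma}H(f).
\]

\smallskip\noindent\emph{Step 2: a drift inequality.}
If $\tau_n(u)<\frac12$, then $[u]\le2(4n+1)^d\|u\|_\infty^a$. Hence $1\le2\tau_n+C_n\phi_*$. By \eqref{eq:K2} we have $T^n\tau_n\le C\rme^{-\eta n}$, so for some $n_0$
\begin{equation}\label{eq:drift}
T^{n_0}1\le\tfrac12+C\,T^{n_0}\phi_*\le\tfrac12+Ch.
\end{equation}
Iterating, we get
\begin{equation}\label{eq:drift2}
T^n1\le C\rme^{-\eta n}+Ch\qquad\text{for all }n.
\end{equation}

\smallskip\noindent\emph{Step 3: a maximum principle.}
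Consider the Markov operator $Q\chi:=T(h\chi)/h$. We claim that \emph{a bounded, continuous, invariant real function $\chi$ with $\chi\le Q\chi$ attains its supremum $\bar\chi$}.

For $N\ge n$ we have $Q^N\tau_n\le T^{N-n}(T^n\tau_n)/h$. By \eqref{eq:drift2}, $\limsup_NQ^N\tau_n(f)\le C\rme^{-\eta n}$ for every $f$. Given $j\in\N$, choose $f$ with $\chi(f)>\bar\chi-1/j$ and set
\[
G_j:=j(\bar\chi-\chi)+\sum_{n\le j}\rme^{\eta n/2}\tau_n.
\]
Then $Q^NG_j(f)\le C$ for large $N$, with $C$ independent of $j$. So there is $f_j\in\cX$ with $G_j(f_j)\le C$. We normalize $[f_j]=1$ and put the maximizer of $f_j$ at the origin. Then $\sum_{|y|>2n}f_j(y)^a\le C\rme^{-\eta n/2}$ for $n\le j$. Hence a subsequence converges in $\cX$, and $\chi=\bar\chi$ at the limit.

\smallskip\noindent\emph{Step 4: peripheral eigenfunctions.}
Suppose that $T_{\alpha+it}\phi=\rme^{\gamma+i\vartheta}\phi$ for some $t,\vartheta\in\R$ and some non-zero $\phi\in\cB$. Since $|\phi|\le\|\phi\|_\infty T^n1$, \eqref{eq:drift2} gives $|\phi|\le Ch$. The function $\psi(f):=[f]^{it/a}\phi(f)/h(f)$ is thus bounded and continuous. It satisfies $\psi(cf)=c^{it}\psi(f)$ and
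\begin{equation}\label{eq:avg}
\rme^{in\vartheta}\psi(f)=\bbE\bigg[\frac{H(fM_n)}{\rme^{n\gamma}H(f)}\,\psi(fM_n)\bigg].
\end{equation}
Call $f$ \emph{rigid} if $\psi(fM_n)=\rme^{in\vartheta}\psi(f)$ almost surely for every $n$. By Step 3, $|\psi|$ attains its supremum at some $g$, and $\psi(g)\ne0$. The right side of \eqref{eq:avg} is an average with a strictly positive density, so $g$ is rigid.

We first show that $t=0$. Let $s$ be in the support of $\omega$. With positive probability, $gM_1=(gq)\,\zeta(1,\cdot)$ is arbitrarily close in $\cX$ to $\rme^{\beta s-\lambda(\beta)}gq$. Indeed, it suffices to ask that $\omega(1,\cdot)$ be close to $s$ on a large finite set, because the contribution of the other sites is independent and has small mean. By continuity,
\[
\rme^{it(\beta s-\lambda(\beta))}\psi(gq)=\rme^{i\vartheta}\psi(g)\neq0.
\]
So $\rme^{it\beta s}$ is constant on the support of $\omega$. As the law is non-lattice, $t=0$.

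Next we show that \emph{$\psi$ takes the same value at all rigid functions}. Let $f,f'$ be rigid. After translations we may assume that $c:=\min\{f(0),f'(0)\}>0$. Put $u:=fM_n$ and $v:=f'M_n$. If $[u]\le[v]$, then
\[
H(u)\,|\psi(u)-\psi(v)|=[u]^r\big|\phi(u)-\phi(v)+\psi(v)\big(h(v)-h(u)\big)\big|\le C[u]^r\Delta(u,v),
\]
and symmetrically otherwise. Moreover $\min\{H(u),H(v)\}\ge c^\alpha H(\delta_0M_n)$ by monotonicity, and $|\psi(u)-\psi(v)|=|\psi(f)-\psi(f')|$ by rigidity. Taking expectations and using \eqref{eq:K1},
\[
c^\alpha\rme^{n\gamma}\,|\psi(f)-\psi(f')|\le C_{f,f'}\,\rme^{n(\gamma-\eta)}.
\]
Letting $n\to\infty$, we get $\psi(f)=\psi(f')$.

Almost surely $gM_1$ is rigid too, so $\rme^{i\vartheta}=1$. Passing to real and imaginary parts, we may now assume that $\psi$ is real. By Step 3 it attains its maximum and its minimum, and by \eqref{eq:avg} it does so at rigid functions. Hence $\psi$ is constant, i.e.\ $\phi$ is a multiple of $h$.

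\smallskip\noindent\emph{Step 5: conclusion.}
Together with Lemma~\ref{le:qc}, Step 4 proves the statement for $t\ne0$. It also shows that the only spectral value of $T$ on the unit circle is $1$, with eigenspace spanned by $h$. There is no Jordan block, because $\sup_n\|T^n\phi\|_\infty<\infty$ by \eqref{eq:drift2}. So $T^n\phi$ converges exponentially fast to $\nu(\phi)h$, where $\nu(\phi)=\lim_nT^n\phi(\delta_0)$ is a positive functional with $\nu(1)\ge\nu(h)=1$. Applying $\nu$ to the first inequality in \eqref{eq:drift} gives $\nu(\phi_*)>0$.
\end{proof}

\subsection{Completing the proof}
We apply analytic perturbation theory for an isolated simple eigenvalue \cite[Chapter~VII]{Kat76}. For $z$ in a complex neighborhood of $\alpha$, there are holomorphic $\gamma(z)$, $h_z$, $\nu_z$, equal to $\gamma,h,\nu$ at $z=\alpha$, such that
\begin{equation}\label{eq:pert}
\big\|T_z^n\phi-\rme^{n\gamma(z)}\nu_z(\phi)h_z\big\|\le C\rme^{n(\gamma-\eta)}\|\phi\|.
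\end{equation}
Taking $\phi=\phi_z^{(1)}$ and evaluating at $\delta_0$ we get, uniformly in a smaller neighborhood,
\begin{equation}\label{eq:Zz}
\bbE[Z_n^z]=C_z\,\rme^{n\gamma(z)}\big(1+O(\rme^{-\eta n})\big),\qquad C_z:=\nu_z(\phi^{(1)}_z)\,h_z(\delta_0),
\end{equation}
and $C_\alpha\ge\nu(\phi_*)>0$. For real $z$, this identifies $\gamma(z)$ with the moment Lyapunov exponent, which is therefore analytic.

It remains to show that $\gamma''(\alpha)>0$. By \eqref{eq:Zz}, under the probability proportional to $Z_n^\alpha\,\dd\bbP$, the variance of $\log Z_n$ is $n\gamma''(\alpha)+O(1)$. If $\gamma''(\alpha)=0$, this variance is bounded. Then $|\bbE[Z_n^{\alpha+it}]|\ge\frac12\bbE[Z_n^\alpha]$ for a small fixed $t\ne0$ and all $n$, which contradicts Lemma~\ref{le:gap}.\qed

\section{Proof of Theorem~\ref{th:tail}}\label{sec:proof-tail}

\subsection{A local limit theorem}
We prove a statement that also covers sums and maxima over boxes. Let $\cR_N$ be the set of rectangles of $\Z^d$ with all sides between $N$ and $2N^2$, and write $Z_N(A):=\sum_{x\in A}Z_N(x)$. Reversing the order of the time layers and using the symmetry of $q$, we have the identity in law of random fields
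\begin{equation}\label{eq:rev}
\big(Z_n(x)\big)_{x\in\Z^d}\overset d=\big((\ind M_nq)(x)\big)_{x\in\Z^d}.
\end{equation}

\begin{proposition}\label{pr:llt}
For every $\alpha>0$ there are $c_\alpha,c_\alpha^*\in(0,\infty)$ with the following property. Take any $A_N\in\cR_N$, and let $(Y_N,k_N)$ be one of the pairs
\[
\big(Z_N,\;C_\alpha\big),\qquad\big(Z_N(A_N),\;c_\alpha|A_N|\big),\qquad\big(\|\ind_{A_N}M_Nq\|_\infty,\;c^*_\alpha|A_N|\big).
\]
Define the measure $\mu_N(\cdot):=\bbE[Y_N^\alpha\,\ind_{\{\log Y_N\in\cdot\}}]/(k_N\rme^{N\gamma(\alpha)})$. Let $s_N$ satisfy
\[
\frac{s_N-N\gamma'(\alpha)}{\sqrt{N\gamma''(\alpha)}}\to w\in[-\infty,\infty].
\]
Then $\mu_N((-\infty,s_N])\to\Phi(w)$. Moreover, for every a.e.\ continuous $g$ with $|g(s)|\le C/(1+s^2)$,
\begin{equation}\label{eq:llt}
\sqrt{2\pi\gamma''(\alpha)N}\int g(s-s_N)\,\mu_N(\dd s)\;\longrightarrow\;\rme^{-w^2/2}\int g(s)\,\dd s.
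\end{equation}
\end{proposition}

\begin{proof}
Let $z=\alpha+it$. The Fourier transform of $\mu_N$ is $\hat\mu_N(t)=\bbE[Y_N^z]/(k_N\rme^{N\gamma})$. We claim that, for each fixed $t_1$ and uniformly in $t$,
\begin{align}
\hat\mu_N(t)&=(1+o(1))\,\rme^{N(\gamma(z)-\gamma)}&&\text{for }|t|\le N^{-1/3},\label{eq:F1}\\
|\hat\mu_N(t)|&\le CN^C\rme^{-\eta N^{1/3}}&&\text{for }N^{-1/3}\le|t|\le t_1.\label{eq:F2}
\end{align}
In all three cases $\bbE[Y_N^z]=[f]^{z/a}\,T_z^N\phi^{(i)}_z(f)$, with $i\in\{1,2\}$ and $f=\delta_0$ or $f=\ind_{A_N}$, so that $[f]\le CN^{2d}$.

For small $|t|$, the bound \eqref{eq:F2} follows from \eqref{eq:pert}, since $\Re\gamma(z)\le\gamma-\gamma''(\alpha)t^2/4$. For $t$ in a compact set that avoids $0$, Lemma~\ref{le:gap} and the continuity of $z\mapsto T_z$ give $\|T_z^N\|\le C\rme^{N(\gamma-\eta)}$ uniformly. This proves \eqref{eq:F2}.

For the first pair, \eqref{eq:F1} is \eqref{eq:Zz}. For the other two we need the asymptotics of $H_z(\ind_A):=|A|^{z/a}h_z(\ind_A)$, where $A=A_N$. Take $n:=\lceil\log^2N\rceil$ and $|t|\le N^{-1/3}$, so that $|\rme^{n\gamma(z)}|\sim\rme^{n\gamma}$. By \eqref{eq:pert} applied to $\phi^{(3)}_z$,
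\[
\sum_y\bbE\big[(\ind_AM_nq)(y)^z\big]=\rme^{n\gamma(z)}\big(\nu_z(\phi_z^{(3)})H_z(\ind_A)+o(1)\big).
\]
By \eqref{eq:rev}, the term $y$ on the left equals $\bbE[Z_n^z]$ if $y$ is at distance more than $n+1$ from $A^c$. It vanishes if $y$ is at distance more than $n+1$ from $A$. The remaining $O(|A|n/N)$ terms are at most $\bbE[Z_n^\alpha]$ in modulus. By \eqref{eq:Zz}, we get
\[
H_z(\ind_A)=|A|\,\big(C_\alpha/\nu(\phi^{(3)}_\alpha)+o(1)\big).
\]
Now \eqref{eq:pert} with $n=N$ yields \eqref{eq:F1}, with
\[
c_\alpha:=C_\alpha\,\frac{\nu(\phi_\alpha^{(1)})}{\nu(\phi_\alpha^{(3)})},\qquad
c^*_\alpha:=C_\alpha\,\frac{\nu(\phi_\alpha^{(2)})}{\nu(\phi_\alpha^{(3)})}.
\]
These constants are positive and finite because $\nu(\phi_*)>0$.

The rest is the classical argument of Stone \cite{Sto65}. Taking $t=t'/\sqrt N$ in \eqref{eq:F1} gives the convergence of $\mu_N((-\infty,s_N])$. By Fourier inversion and dominated convergence, \eqref{eq:F1} and \eqref{eq:F2} give \eqref{eq:llt} for every continuous integrable $g$ with compactly supported Fourier transform. We apply this to $g(s)=g_0(s)\rme^{i\theta s}$, $\theta\in\R$, where
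\[
g_0(s):=\frac{\sin^2s}{s^2}+\frac{\sin^2(s+1)}{(s+1)^2}\ge\frac{c}{1+s^2}.
\]
By L\'evy's continuity theorem, the shifted and normalized measures in \eqref{eq:llt}, multiplied by $g_0$, converge weakly to $\rme^{-w^2/2}g_0(s)\,\dd s$. Hence \eqref{eq:llt} holds whenever $g/g_0$ is bounded and a.e.\ continuous.
\end{proof}

\subsection{Completing the proof}
The tail asymptotics is \eqref{eq:llt} for $Y_N=Z_N$, with $s_N=N\gamma'(\alpha)$ and $g(s)=\rme^{-\alpha s}\ind_{\{s\ge0\}}$.

It remains to find the range of $\gamma'$. We have $\gamma'(0+)=\tf$ by \eqref{eq:slope}, and clearly $\gamma(\alpha)\le\alpha v_{\max}$. Concatenating loops shows that $\gamma(\alpha)\ge\frac1n\log\bbE[M_n(0,0)^\alpha]$ for even $n$. Therefore
\[
\lim_{\alpha\to\infty}\gamma'(\alpha)=\lim_{\alpha\to\infty}\frac{\gamma(\alpha)}\alpha\ge v_{\max}+\frac1n\log q^n(0,0),
\]
and the last term vanishes as $n\to\infty$.\qed

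\section{Proof of Theorem~\ref{th:stable} and Corollary~\ref{cor:sharp}}\label{sec:proof-stable}

\subsection{Preparation}
We write $L=L_N$. Cut $\Z$ into intervals of lengths alternately $N^2$ and $2N$. Products of these intervals partition $\Z^d$ into rectangles of $\cR_N$, which fall into $2^d$ classes of translates. Two rectangles of the same class are at distance more than $2N$. Hence \emph{the restrictions of $Z_N(\cdot)$ to the rectangles of one class are independent}.

We call \emph{main class} the one made of cubes of side $N^2$. We keep only the rectangles that meet the support of $\varphi(\cdot/L)$. Their total volume is $O(L^d)$ in the main class and $O(L^d/N)$ in the others. For each rectangle $A$, let $\varphi_A$ be the value of $\varphi(\cdot/L)$ at one of its points, and set
\[
Y_A:=\frac{Z_N(A)}{b_N},\qquad X_A:=\frac1{b_N}\sum_{x\in A}\varphi\big(\tfrac xL\big)Z_N(x).
\]
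Then $|X_A|\le\|\varphi\|_\infty Y_A$ and $|X_A-\varphi_AY_A|\le\epsilon_NY_A$, where $\epsilon_N:=CN^2/L$ is exponentially small.

In the window $(\alpha,w)$, definition \eqref{eq:bN} gives
\begin{equation}\label{eq:logb}
\log b_N=N\gamma'(\alpha)+w\sqrt{N\gamma''(\alpha)}+o(\sqrt N).
\end{equation}
We apply \eqref{eq:llt} with $s_N=\log b_N$ and $g(s)=G(\rme^s)\rme^{-\alpha s}$. This yields, uniformly in $A\in\cR_N$,
\begin{equation}\label{eq:levy}
\frac{L^d}{|A|}\,\bbE[G(Y_A)]\;\longrightarrow\;\int_0^\infty G(y)\,\frac{\dd y}{y^{1+\alpha}},
\end{equation}
for every a.e.\ continuous $G$ such that $|G(y)|\le C\min\{y^{\alpha+\eta},y^{\alpha-\eta}\}$ for some $\eta>0$.

\subsection{The stable regime}
Let $\alpha\in(0,2)$. We first check that
\begin{equation}\label{eq:squares}
\sum_A\big|\bbE[\rme^{iX_A}]-1\big|^2\le C\sum_A\bbE[\min\{Y_A,1\}]^2\longrightarrow0.
\end{equation}
For $\alpha<1$, the sum is $O(N^{2d}/L^d)$ by \eqref{eq:levy}. For $\alpha\ge1$ we use $\bbE[Y_A]=|A|/b_N$, which bounds the sum by $CN^{2d}L^d/b_N^2$. This is exponentially small, because $2\gamma'(\alpha)-J(\alpha)=(2-\alpha)\gamma'(\alpha)+\gamma(\alpha)>0$.

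Set $\Psi(x,y):=\rme^{ix}-1-ix\chi_\alpha(y)$. By independence and \eqref{eq:squares}, if $A$ ranges over one class,
\begin{equation}\label{eq:char}
\bbE\Big[\rme^{i\sum_A(X_A-\bbE[X_A\chi_\alpha(Y_A)])}\Big]=\exp\Big(\sum_A\bbE[\Psi(X_A,Y_A)]+o(1)\Big).
\end{equation}
The functions $y\mapsto\Psi(sy,y)$ satisfy the growth condition required in \eqref{eq:levy}, uniformly for $|s|\le\|\varphi\|_\infty$. So does
\[
G_\epsilon(y):=\sup\big\{|\Psi(sy,y)-\Psi(s'y,y)|:\ |s|,|s'|\le\|\varphi\|_\infty,\ |s-s'|\le\epsilon\big\},
\]
and $\int G_\epsilon(y)y^{-1-\alpha}\dd y\to0$ as $\epsilon\downarrow0$. Therefore \eqref{eq:levy} gives, uniformly in $A$,
\[
\bbE[\Psi(X_A,Y_A)]=\frac{|A|}{L^d}\bigg(\int_0^\infty\Psi(\varphi_Ay,y)\,\frac{\dd y}{y^{1+\alpha}}+o(1)\bigg).
\]
By Riemann sum approximation, \eqref{eq:char} converges to $\bbE[\rme^{i\langle\xi_\alpha,\varphi\rangle}]$ for the main class, and to $1$ for the other classes. The same holds for all multiples of $\varphi$. So the centered sum over the main class converges in law to $\langle\xi_\alpha,\varphi\rangle$, and the other centered sums vanish in probability.

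It remains to identify the centering. For $\alpha\neq1$, the sum of $\bbE[X_A\chi_\alpha(Y_A)]$ over all rectangles is exactly $b_N^{-1}m_N\sum_x\varphi(x/L)$. For $\alpha=1$ we define, with $A$ a cube of the main class,
\[
m_N:=|A|^{-1}\,\bbE\big[Z_N(A)\ind_{\{Z_N(A)\le b_N\}}\big].
\]
Then $m_N\to\Phi(w)$ by Proposition~\ref{pr:llt} and \eqref{eq:logb}; note that $c_1=1$, since $\bbE[Z_N(A)]=|A|$. The two centerings differ by at most $C(\epsilon_N+1/N)L^d/b_N$. This vanishes, because $L^d/b_N=O(\sqrt N)$.

\subsection{The Gaussian regime}
We now take $\alpha=2$ and redefine $b_N:=(c_2L^d\rme^{N\gamma(2)})^{1/2}$. Then $s_N=\log b_N$ satisfies the assumption of Proposition~\ref{pr:llt}, with the given $w$. Since $L^d/b_N^2$ is exponentially small, \eqref{eq:squares} and \eqref{eq:char} still hold, with $\chi_2=1$. We expand
\[
\Psi(X_A,Y_A)=-\tfrac12\big(\varphi_A^2+O(\epsilon_N)\big)Y_A^2\,\ind_{\{Y_A\le1\}}+O\big(\min\{Y_A^3,Y_A\}\big).
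\]
By Proposition~\ref{pr:llt}, uniformly in $A$,
\begin{align*}
\frac{L^d}{|A|}\,\bbE\big[Y_A^2\ind_{\{Y_A\le1\}}\big]&=\mu_N((-\infty,s_N])\to\Phi(w),\\
\frac{L^d}{|A|}\,\bbE\big[\min\{Y_A^3,Y_A\}\big]&=\int\rme^{-|s-s_N|}\,\mu_N(\dd s)\to0.
\end{align*}
Thus \eqref{eq:char} converges to $\exp(-\frac12\Phi(w)\|\varphi\|_{L^2}^2)$ for the main class and to $1$ for the others. This completes the proof of Theorem~\ref{th:stable}.\qed

\subsection{Proof of Corollary~\ref{cor:sharp}}
It suffices to show that the normalizations in Theorem~\ref{th:stable} are $o(L^d)$ to obtain part (1). In a window $(\alpha,w)$ with $\alpha\in(0,2)$, $\alpha\ne1$, the ratio $b_N/L^d$ has exponential rate
\[
\gamma'(\alpha)-J(\alpha)=\gamma(\alpha)+(1-\alpha)\gamma'(\alpha)<\gamma(1)=0,
\]
by strict convexity. For $\alpha=1$ the ratio is $O(N^{-1/2})$. For $dc\ge J(2)$ we use that $J(2)>\gamma(2)$, again by strict convexity.

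For part (2), let $dc=J(\alpha)$ with $\alpha<1$. Then $\mathcal Z_N/b_N$ converges in law to a strictly positive variable, and $b_N\asymp N^{-1/(2\alpha)}\rme^{N\gamma'(\alpha)}$. This tends to $0$ for $\alpha\le\alpha_0$ and to $\infty$ for $\alpha>\alpha_0$. The case $c\ge\hat c$ follows from part (1). Finally, $L=N^{1/(2d)}\rme^{\tilde cN}$ lies in the window $(\alpha_0,0)$, and for this choice $b_N$ is constant.\qed

\section{Proof of Theorem~\ref{th:max}}\label{sec:proof-max}

We use the partition of Section~\ref{sec:proof-stable}. Given a rectangle $A$, let $A^+$ and $A^-$ be obtained by enlarging and by shrinking $A$ by $N+1$ on each side. Then
\[
\|\ind_{A^-}M_Nq\|_\infty\le\max_{x\in A}\,(\ind M_Nq)(x)\le\|\ind_{A^+}M_Nq\|_\infty .
\]
By \eqref{eq:rev}, the middle term has the law of $\max_{x\in A}Z_N(x)$. By Proposition~\ref{pr:llt}, relation \eqref{eq:levy} also holds for the two outer terms divided by $b_N$, with an extra factor $c_\alpha^*/c_\alpha$. We take $G(y)=\ind_{\{y>\rme^s\}}$. For a cube of the main class we have $|A^\pm|\sim|A|$, so
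\[
\bbP\Big(\max_{x\in A}Z_N(x)>b_N\rme^s\Big)\sim\frac{|A|}{L^d}\,\kappa_\alpha\rme^{-\alpha s},\qquad\kappa_\alpha:=\frac{c_\alpha^*}{\alpha c_\alpha}.
\]
For the other rectangles, the same probability is $O(|A|/L^d)$.

The cubes of the main class contained in $[1,L]^d$ are independent and have total volume $(1+o(1))L^d$. They give the limit $\exp(-\kappa_\alpha\rme^{-\alpha s})$. The remaining rectangles that meet $[1,L]^d$ have total volume $o(L^d)$, so they are negligible by a union bound.\qed

\appendix
\section{Proof of Lemma~\ref{le:super}}\label{sec:app}

The idea of concatenating rare peaks of the partition function, and of looking for them in a large space-time box, comes from the work of Junk and Lacoin \cite{JL24,JL25}.

Since $\gamma$ is convex and $\gamma(0)=0$, the lemma can fail only if $\gamma$ is linear on $[0,\alpha_1+\alpha_2]$. By \eqref{eq:slope}, it then suffices to prove that
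\[
\alpha_*:=\sup\{\alpha\ge0:\gamma(\alpha)=\alpha\tf\}
\]
is zero. We have $\alpha_*<1$, because $\gamma(1)=0>\tf$. Suppose that $\alpha_*>0$, and fix exponents
\[
\tfrac12\alpha_*<a_1<a_2<\alpha_*<a_3<1,\qquad a_3-a_1\le\frac{\alpha_*}{4(d+1)}.
\]
Let $W_n(y):=\rme^{-n\tf}M_n(0,y)$. We establish three facts.

\smallskip
First, subadditivity of $s\mapsto s^{a_1}$ gives $\bbE[Z_{jn}^{a_1}]\le(\sum_y\bbE[M_n(0,y)^{a_1}])^j$. Letting $j\to\infty$,
\begin{equation}\label{eq:A1}
\sum_y\bbE[W_n(y)^{a_1}]\ge1\qquad\text{for all }n.
\end{equation}

Second, we have the maximal inequality
\begin{equation}\label{eq:A2}
\bbP\big(W_n(y)\ge u\text{ for some }n\ge1,\ y\in\Z^d\big)\le u^{-a_2}\qquad\text{for all }u>0.
\end{equation}
Otherwise, for some $u>1$ and $n_1$, the event restricted to $n\le n_1$ has probability $p>u^{-a_2}$. Restart from the first point $(n,y)$ where $W_n(y)\ge u$; the disorder after this stopping time is fresh. After $j$ repetitions we get $\sum_{n\le jn_1}\bbE[(\rme^{-n\tf}Z_n)^{a_2}]\ge(pu^{a_2})^j$. This grows exponentially in $j$, contradicting $\gamma(a_2)=a_2\tf$.

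Third, there are $n_0$, $y_0$ and $u_0>1$ such that
\begin{equation}\label{eq:A3}
\bbP\big(W_{n_0}(y_0)\ge u_0\big)\ge u_0^{-a_3}.
\end{equation}
Otherwise, for $a'\in(\alpha_*,a_3)$, the moments $\bbE[W_n(y)^{a'}]$ are bounded uniformly in $n$ and $y$. Summing over $y$ gives $\gamma(a')\le a'\tf$, which contradicts the definition of $\alpha_*$.

\smallskip
Now let $j$ be large, and set $\ell:=jn_0$, $u:=u_0^j$ and $p:=\bbP(W_\ell(jy_0)\ge u)$. Concatenating \eqref{eq:A3} and using \eqref{eq:A2}, we get $u^{-a_3}\le p\le u^{-a_2}$. Let $R$ be the largest integer with $2(3R)^{d+1}\le u^{a_2}$; it grows exponentially in $j$.

Let $\mathcal P$ be the set of points $(n,y)$ with $n\in\ell\N$, $n\le R$, $|y|\le n$ and $y$ in a given residue class modulo $(2\ell+1)\Z^d$. Then $p|\mathcal P|\le\frac12$. Fix $t>0$. For $(n,y)\in\mathcal P$, let $E_{n,y}:=\{W_n(y)\ge t\}$, and let $E'_{n,y}$ be the event $\{W_\ell(jy_0)\ge u\}$ for the disorder shifted by $(n,y)$.

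The events $E'_{n,y}$ depend on disjoint boxes, so they are independent. For two distinct points of $\mathcal P$ with $n\le\bar n$, the events $E'_{n,y}$ and $E'_{\bar n,\bar y}$ depend only on times after $n$. Hence $\bbP(E_{n,y}\cap E'_{n,y}\cap E'_{\bar n,\bar y})=p^2\,\bbP(E_{n,y})$. On $E_{n,y}\cap E'_{n,y}$ we have $W_{n+\ell}(y+jy_0)\ge tu$. So \eqref{eq:A2} and Bonferroni's inequality give
\[
\min\{1,(tu)^{-a_2}\}\ge\bbP\Big(\bigcup_{(n,y)\in\mathcal P}E_{n,y}\cap E'_{n,y}\Big)\ge\frac p2\sum_{(n,y)\in\mathcal P}\bbP\big(W_n(y)\ge t\big).
\]
We sum over the $(2\ell+1)^d$ residue classes and integrate against $a_1t^{a_1-1}\dd t$. By \eqref{eq:A1} and the choice of the exponents,
\[
\lfloor R/\ell\rfloor\le C(2\ell+1)^du^{a_3-a_1}\le C(2\ell+1)^dR^{1/2}.
\]
This is false for large $j$, because $\ell$ grows only linearly in $j$. Hence $\alpha_*=0$.\qed

\begin{thebibliography}{CSZ23x}

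\bibitem[Ben09]{Ben09} I. Ben-Ari. Large deviations for partition functions of directed polymers in an IID field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009), 770--792.

\bibitem[BBM05]{BBM05} G. Ben Arous, L. Bogachev, S. Molchanov. Limit theorems for sums of random exponentials. \emph{Probab. Theory Relat. Fields} 132 (2005), 579--612.

\bibitem[B+26]{B+26} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie, N. Zygouras. The Critical 2D KPZ Process. arXiv:2610.31614 (2026).

\bibitem[BCT25]{BCT25} Q. Berger, F. Caravenna, N. Turchi. Strong disorder for Stochastic Heat Flow and 2D directed polymers. arXiv:2508.02478 (2025).

\bibitem[BN26]{BN26} Q. Berger, S. Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707 (2026).

\bibitem[BTZ26]{BTZ26} Q. Berger, N. Turchi, N. Zygouras. Fractional moments of the Stochastic Heat Flow and 2D directed polymers. arXiv:2608.13359 (2026).

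\bibitem[BM16]{BM16} D. Buraczewski, S. Mentemeier. Precise large deviation results for products of random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016), 1474--1513.

\bibitem[CC22]{CC22} F. Caravenna, F. Cottini. Gaussian limits for subcritical chaos. \emph{Electron. J. Probab.} 27 (2022).

\bibitem[CCR25]{CCR25} F. Caravenna, F. Cottini, M. Rossi. Quasi-critical fluctuations for 2d directed polymers. \emph{Ann. Appl. Probab.} 35 (2025). arXiv:2307.02453.

\bibitem[CSZ17]{CSZ17} F. Caravenna, R. Sun, N. Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27 (2017), 3050--3112.

\bibitem[CSZ23]{CSZ23} F. Caravenna, R. Sun, N. Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023), 325--460.

\bibitem[CV06]{CV06} F. Comets, V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006), 267--277.

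\bibitem[CNZ26]{CNZ26} C. Cosco, S. Nakajima, O. Zeitouni. Maximum of the two-dimensional directed polymer in the critical window. arXiv:2610.41989 (2026).

\bibitem[CM07]{CM07} M. Cranston, S. Molchanov. Quenched to annealed transition in the parabolic Anderson problem. \emph{Probab. Theory Relat. Fields} 138 (2007), 177--193.

\bibitem[DT21]{DT21} S. Das, L.-C. Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57 (2021), 778--799.

\bibitem[GSc15]{GSc15} J. G\"artner, A. Schnitzler. Stable limit laws for the parabolic Anderson model between quenched and annealed behaviour. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015), 194--206.

\bibitem[GS13]{GS13} N. Georgiou, T. Sepp\"al\"ainen. Large deviation rate functions for the partition function in a log-gamma distributed random potential. \emph{Ann. Probab.} 41 (2013), 4248--4286.

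\bibitem[JL24]{JL24} S. Junk, H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562 (2024).

\bibitem[JL25]{JL25} S. Junk, H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113 (2025).

\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985), 105--150.

\bibitem[KM59]{KM59} S. Karlin, J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959), 1141--1164.

\bibitem[Kat76]{Kat76} T. Kato. \emph{Perturbation Theory for Linear Operators}. Second edition, Springer (1976).

\bibitem[KY22]{KY22} K. Kim, J. Yi. Limit theorems for time-dependent averages of nonlinear stochastic heat equations. \emph{Bernoulli} 28 (2022), 214--238.

\bibitem[Lac10]{Lac10} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Commun. Math. Phys.} 294 (2010), 471--503.

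\bibitem[LP82]{LP82} \'E. Le Page. Th\'eor\`emes limites pour les produits de matrices al\'eatoires. In \emph{Probability Measures on Groups}, Lecture Notes in Math. 928, Springer (1982), 258--303.

\bibitem[LW09]{LW09} Q. Liu, F. Watbled. Exponential inequalities for martingales and asymptotic properties of the free energy of directed polymers in a random environment. \emph{Stochastic Process. Appl.} 119 (2009), 3101--3132.

\bibitem[Nus70]{Nus70} R. D. Nussbaum. The radius of the essential spectrum. \emph{Duke Math. J.} 37 (1970), 473--478.

\bibitem[Sto65]{Sto65} C. Stone. A local limit theorem for nonlattice multi-dimensional distribution functions. \emph{Ann. Math. Statist.} 36 (1965), 546--551.

\end{thebibliography}
\end{document}
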